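\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\ie}{{\em i.e.}\ }
\newcommand{\cf}{{\em cf.}\ }

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}

\newcommand{\opname}[1]{\operatorname{\mathsf{#1}}}
\newcommand{\ind}{\opname{ind}\nolimits}
\newcommand{\Hom}{\opname{Hom}}
\newcommand{\End}{\opname{End}}
\newcommand{\Ext}{\opname{Ext}}
\newcommand{\EE}{\opname{E}}
\newcommand{\add}{\opname{add}}
\newcommand{\rk}{\opname{rk}}
\newcommand{\cok}{\opname{cok}}
\renewcommand{\ker}{\opname{ker}}
\newcommand{\Spec}{\opname{Spec}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cw}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[On the mutation of non-commutative crepant resolutions]
{On the mutation of non-commutative crepant resolutions in dimension three}
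\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Let $R$ be a three-dimensional complete local normal Gorenstein ring
  which admits a non-commutative crepant resolution (NCCR). Its genus
  is half the rank of the Euler form on the finite length modules over
  an NCCR. We show that if the genus is at most one, then any two
  NCCRs of $R$ are linked by Iyama-Wemyss mutations. The singularity
  need not be isolated, graded or toric. In genus zero, each mutation
  can be chosen to replace one indecomposable summand, and in genus
  one, to replace one or three. In arbitrary genus $g$, we reduce the
  problem to exchanges of at most $2g$ summands. The proof uses the
  index in the $2$-Calabi-Yau category of reflexive modules and
  produces rigid modules as solutions of linear programs.
\end{abstract}

\maketitle

\section{Introduction}

Dehy and Keller \cite{DehyKeller08} showed that the index classifies
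the rigid objects of a $2$-Calabi-Yau category with a cluster-tilting
object, and they computed the indices of those which can be reached by
mutation. This leaves the question of which rigid objects can be
reached. The question has a geometric form, which concerns Van den
Bergh's non-commutative crepant resolutions (NCCRs) \cite{VdB04b}.
Crepant resolutions of a threefold are linked by flops, and Iyama and
Wemyss \cite{IyamaWemyss14} introduced the mutation of NCCRs as the
algebraic counterpart of a flop. Are any two NCCRs of a Gorenstein
threefold singularity linked by mutations? We refer to
\cite{VdB22} \cite{NordskovaVdB26} \cite{Bousseau26} for discussions
of this problem.

To state our answer, we fix a complete local normal Gorenstein algebra
$R$ of dimension three over an algebraically closed field $k$ of
characteristic zero, with residue field $k$. A reflexive module $M$
{\em gives an NCCR} if $\Lambda=\End_R(M)$ is Cohen-Macaulay and of
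global dimension three. We suppose that such a module exists. If $U$
is a non zero direct summand of $M$ and $U^0\to M$ is a right
$\add U$-approximation with kernel $M'$, then the {\em mutation}
$\mu_U(M)=U\oplus M'$ again gives an NCCR. We say that it
{\em replaces} the indecomposable summands of $M$ outside $\add U$,
and that it is {\em simple} if it replaces only one. The Euler form on
the $\Lambda$-modules of finite length is antisymmetric. Its rank $2g$
depends only on $R$, and we call $g$ the {\em genus} of $R$. For
basic modules $M$ and $N$ giving NCCRs, we prove the following
(Theorem~\ref{ss:main}):
\begin{itemize}
\item[-] if $g=0$, then $N$ is obtained from $M$ by a sequence of
  simple mutations;
\item[-] if $g=1$, then $N$ is obtained from $M$ by a sequence of
  mutations, each of which replaces one or three summands;
\item[-] for any $g$, one can pass from $M$ to $N$ by mutations which
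  replace at most $2g+1$ summands and by exchanges of at most $2g$
  summands on whose simple modules the Euler form is non-degenerate.
\end{itemize}
The summands common to $M$ and $N$ can be kept throughout. In
particular, if $R$ is an isolated singularity of genus at most one,
the cluster-tilting objects of its stable category of Cohen-Macaulay
modules are linked by such mutations.

If some NCCR is derived equivalent to a crepant resolution, the genus
is at most the number of exceptional divisors over the closed point
(section~\ref{ss:examples}). Thus the first statement applies to all
compound Du Val singularities with a crepant resolution, isolated or
not. The first two cover the Gorenstein toric singularities whose
polygon has at most one interior lattice point, the anticanonical
cones over del Pezzo surfaces with Du Val singularities whenever they
have an NCCR, and the quotients by finite subgroups of $SL_3(k)$ with
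at most two conjugacy classes of elements without eigenvalue $1$.

Let us compare this with earlier work. Connectedness under simple
mutations was proved for terminal singularities by Iyama-Wemyss
\cite{IyamaWemyssTits}, and for anticanonical cones over smooth del
Pezzo surfaces by Nordskova-Van den Bergh \cite{NordskovaVdB26} and
Bousseau \cite{Bousseau26}, using geometric helices. Nakajima
\cite{Nakajima19} treated the toric singularities of reflexive
polygons, for those NCCRs which are given by sums of modules of rank
one. For other special families, see \cite{HaraHirano23}
\cite{Tomonaga25} \cite{Tomonaga26}. Our proof needs no
classification of the NCCRs. On cones over smooth del Pezzo surfaces,
the results of \cite{NordskovaVdB26} \cite{Bousseau26} are finer than
ours, since they use only simple mutations. We use a mutation of three
summands only when a certain linear form has opposite signs on two
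NCCRs, as in Plamondon's example of the Markov quiver
\cite[Example~4.3]{Plamondon13}. We do not settle the problem for
$g\geq 2$. What remains there are the non-degenerate exchanges of four
or more summands in the third statement.

The proof has three steps. First, the reflexive modules form a
$2$-Calabi-Yau exact category, in which the dimension of the
extensions between a fixed module and a general one is a convex
piecewise linear function of the index of the latter. This rests on a
theorem of Fei \cite{Fei23}. Second, a module which minimizes a
suitable function of this kind is rigid, because a self-extension
would do better. By varying the function, we obtain chains of
compatible rigid modules, and we can argue by induction on the number
of summands to be replaced. Third, in genus one the induction ends
with two summands, and there we conclude by a descent along the
suspension functor. The induction over common summands is modelled on
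the usual treatment of arc complexes, \cf \cite{Hatcher91}. Connecting
two models by varying a minimization problem is an idea familiar from
birational geometry, \cf \cite{HaconMcKernan13} \cite{LiuXu24}.

\section{Reflexive modules form a $2$-Calabi-Yau category}

We keep the assumptions of the introduction. We write $\m$ for the
maximal ideal of $R$ and $\Spec^\circ R$ for the punctured spectrum.
Unless another ring is mentioned, a {\em module} is a finitely
generated reflexive $R$-module. Since $R$ is complete, modules
decompose uniquely into indecomposables.

\subsection{Extensions are finite-dimensional and self-dual}
\label{ss:ext}
Restriction is an equivalence from the category of modules onto that
of reflexive sheaves on $\Spec^\circ R$. We call a sequence of modules
$Y\to W\to X$ a {\em conflation} if it becomes a split short exact
sequence at each point of $\Spec^\circ R$. The conflations with end
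terms $Y$ and $X$ are classified by
\[
\EE(X,Y)=H^1(\Spec^\circ R,\Hom_R(X,Y))=H^2_\m(\Hom_R(X,Y)).
\]
For each module $Z$, a conflation yields an exact sequence
\begin{multline*}
0\to \Hom_R(Z,Y)\to\Hom_R(Z,W)\to\Hom_R(Z,X)\\
\to\EE(Z,Y)\to\EE(Z,W)\to\EE(Z,X),
\end{multline*}
and similarly in the other variable.

\begin{lemma}
The space $\EE(X,Y)$ is finite-dimensional, and its dual is
bifunctorially isomorphic to $\EE(Y,X)$.
\end{lemma}

\begin{proof}
The module $H=\Hom_R(X,Y)$ is reflexive, hence Cohen-Macaulay on
$\Spec^\circ R$. So $\Ext^1_R(H,R)$ has finite length, and by local
duality it is dual to $H^2_\m(H)$. As $R$ has depth three, this
$\Ext^1$ can be computed on $\Spec^\circ R$, where it equals
$H^1(\Spec^\circ R,H^*)$. Finally, since $R$ is normal, the trace
identifies $H^*$ with $\Hom_R(Y,X)$.
\end{proof}

We put $e(X,Y)=\dim\EE(X,Y)=e(Y,X)$. For a conflation as above, we
have $e(Z,W)\leq e(Z,X)+e(Z,Y)$. We call $X$ and $Y$ {\em compatible}
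if $e(X,Y)=0$, and $X$ {\em rigid} if $e(X,X)=0$. So $X$ is rigid iff
$\End_R(X)$ is Cohen-Macaulay, \ie iff $X$ is modifying in the sense
of \cite{IyamaWemyss14}.

\subsection{NCCRs are given by the maximal rigid modules}
\label{ss:IW}
We need the following results of Iyama-Wemyss
\cite[1.13, 1.16, 1.19 and 1.23]{IyamaWemyss14}, which hold because
$R$ has an NCCR.
\begin{itemize}
\item[-] A module gives an NCCR iff it is maximal rigid, and each
  rigid module is a direct summand of such a module.
\item[-] If $M$ and $N$ give NCCRs, then $\Hom_R(M,N)$ is a tilting
  module over $\End_R(M)$, with endomorphism algebra $\End_R(N)$.
\item[-] If $M$ gives an NCCR, then so does $\mu_U(M)$ for each non
  zero direct summand $U$ of $M$.
\end{itemize}
From now on, {\em maximal module} means basic maximal rigid module,
and we make $\mu_U(M)$ basic by deleting repeated summands. All
maximal modules have the same number $n$ of indecomposable summands.

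\subsection{The index is additive up to a module of finite length}
\label{ss:index}
Fix a maximal module $M=M_1\oplus\cdots\oplus M_n$. Let
$\Lambda=\End_R(M)$, and let $S_1,\ldots,S_n$ be the simple
$\Lambda$-modules. To a module $X$, we attach the $\Lambda$-modules
\[
FX=\Hom_R(M,X) \quad\mbox{and}\quad GX=\EE(M,X).
\]
The functor $F$ is fully faithful, also after localization, and $GX$
has finite length. The algebra $\Lambda$ is $3$-Calabi-Yau, and the
Auslander-Buchsbaum formula holds for it and for its localizations
\cite{IyamaReiten08} \cite{IyamaWemyss14}. Hence $FX$ has projective
dimension at most one and is projective at each point of
$\Spec^\circ R$. So there is a conflation
\[
M^1\to M^0\to X
\]
with $M^0$ and $M^1$ in $\add M$. We call it a {\em presentation} of
$X$. The functor $F$ takes each presentation to a projective
resolution, because $GM=0$.

Let $K$ be the free abelian group on the symbols $[M_i]$. We identify
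it with the Grothendieck group of finitely generated
$\Lambda$-modules. The {\em index} of $X$ is
\[
\ind(X)=[M^0]-[M^1]=[FX]\in K.
\]
The indices of the indecomposable summands of any maximal module form
a basis of $K$, since they are the classes of the summands of a
tilting module. This is the analogue of the basis theorem of
\cite{DehyKeller08}. The next lemma is the analogue of a formula of
Palu \cite{Palu08}.

\begin{lemma}
Let $Y\to W\to X$ be a conflation and $C$ the image of the connecting
map $FX\to GY$. Then $\ind(W)=\ind(X)+\ind(Y)-[C]$.
\end{lemma}

\begin{proof}
The sequence $0\to FY\to FW\to FX\to C\to 0$ is exact.
\end{proof}

\subsection{The genus does not depend on the NCCR}
\label{ss:genus}
For $\theta=\sum\theta_i[M_i]$ in $K_\R=K\otimes\R$ and a
$\Lambda$-module $L$ of finite length, we put
\[
\langle\theta,L\rangle=\sum_i\theta_i\dim\Hom_\Lambda(FM_i,L).
\]
Then $\langle[L'],L\rangle$ is the Euler form $\chi(L',L)$. By the
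Calabi-Yau property, the matrix $B$ with entries
$b_{ij}=\chi(S_i,S_j)$ is skew-symmetric. We have
\[
[S_i]=\sum_j b_{ij}[M_j].
\]
Let $U$ be a direct summand of $M$, possibly zero. Let $J$ be the set
of those $j$ for which $M_j$ is not a summand of $U$. We write $m(U)$
for the number of its elements, $B_U$ for the submatrix
$(b_{ij})_{i,j\in J}$ and $2g_U$ for the rank of $B_U$. Thus the genus
of $R$ is $g=g_0$.

These numbers do not depend on the choice of the maximal module $M$
containing $U$. Indeed, $B_U$ is the matrix of the Euler form on the
category of bounded complexes $L$ with homology of finite length such
that $\opname{RHom}_\Lambda(FU,L)=0$. If $N$ is another choice, the
derived equivalence given by $FN$ takes this category to the
corresponding one for $N$. If $U$ is a summand of a basic rigid module
$V$, we have $g_V\leq g_U$.

\subsection{A module which is not rigid can be improved}
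\label{ss:improve}

\begin{lemma}
If $X$ is not rigid, there is a conflation $X\to W\to X$ such that
$e(M,W)<2e(M,X)$.
\end{lemma}

\begin{proof}
It suffices to find a class in $\EE(X,X)$ whose connecting map
$FX\to GX$ is non zero. Let $p:M^0\to X$ be the second map of a
presentation. If all the connecting maps vanish, then
$p^*:\EE(X,X)\to\EE(M^0,X)$ vanishes. So the map
$\Hom_R(M^1,X)\to\EE(X,X)$ is surjective. Since each morphism
$M^1\to X$ factors through $p$, it follows that
$p_*:\EE(X,M^0)\to\EE(X,X)$ is surjective. But $p_*$ is dual to $p^*$
by Lemma~\ref{ss:ext}. Hence it vanishes and $X$ is rigid.
\end{proof}

\section{How the extensions of a general module depend on its index}

\subsection{Local weights}
\label{ss:local}
There are finitely many non maximal primes $\p$ such that $R_\p$ is
singular, and they have height two. For each of them and each
indecomposable summand $I$ of the completion of $M_\p$, consider the
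function taking a module $X$ to the multiplicity of $I$ in the
completion of $X_\p$. We call these functions, together with the rank
$\rk$, the {\em local weights}. They are additive on conflations. So
each local weight $\rho$ is given by a linear form on $K$, with
$\rho(X)=\rho(\ind X)$. It vanishes on the classes $[S_i]$, whose
projective resolutions are split exact on $\Spec^\circ R$.

We call $\theta\in K_\R$ {\em ample} if $\rho(\theta)>0$ for each
local weight $\rho$, and a module ample if its index is. The ample
vectors form an open convex cone $\Theta$. By the existence of
presentations, $X_\p$ lies in $\add N_\p$ for each module $X$, each
maximal module $N$ and each non maximal prime $\p$. So the local
weights do not depend on $M$, and each maximal module is ample.

We will use the following remark. If $\rho(X)\leq\rho(Y)$ for all
local weights, then $X_\p$ is a direct summand of $Y_\p$ for each non
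maximal prime $\p$. Indeed, if $R_\p$ is regular, both are free.
Otherwise, there is a split monomorphism between the completions, and
each morphism $X_\p\to Y_\p$ close enough to it is a split
monomorphism as well.

\subsection{Ample vectors are indices}
\label{ss:bertini}

\begin{lemma}
Each ample $\theta\in K$ of rank at least two is the index of a
module.
\end{lemma}

\begin{proof}
Write $\theta=[M^0]-[M^1]$. We need a morphism $M^1\to M^0$ which is a
split monomorphism at each point of $\Spec^\circ R$. Let
$h_1,\ldots,h_r$ generate $\Hom_R(M^1,M^0)$ and consider
$h=\sum t_ih_i$ over $A=R[t_1,\ldots,t_r]$. The locus
$Z\subset\Spec A$ where $h$ is not a split monomorphism is closed,
being the support of the cokernel of
\[
h^*:\Hom_R(M^0,M^1)\otimes_R A\to\End_R(M^1)\otimes_R A.
\]
We claim that each prime in $Z$ lying over a non maximal prime $\p$
has height at least three. If $R_\p$ is regular, the fibre of $Z$ over
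$\p$ is the preimage, under a linear surjection, of the set of non
injective matrices of size $(a+\rk\theta)\times a$, where
$a=\rk M^1$. So it is empty or of codimension $\rk\theta+1\geq 3$. If
$R_\p$ is singular, then $\p$ has height two, and by the remark in
section~\ref{ss:local}, the fibre of $Z$ is a proper closed subset of
the affine space. This proves the claim.

Choose $c\in k$ such that $t_r-c$ belongs to none of the minimal
primes of $Z$. Each prime in $Z$ which contains $t_r-c$ and lies over
$\Spec^\circ R$ then has height at least four. So the claim remains
true after the substitution $t_r=c$. By induction, we can substitute
scalars for all the $t_i$. Since non maximal primes of $R$ have height
at most two, the resulting morphism has the required property.
\end{proof}

\subsection{General extension numbers are piecewise linear}
\label{ss:tropical}
For a module $Y$ and $\theta\in\Theta$, we define
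\[
e_Y(\theta)=\max_{L\subset GY}\langle\theta,L\rangle
+\sup_{FY\twoheadrightarrow L}\langle-\theta,L\rangle ,
\]
where the supremum is taken over the quotients of finite length. This
function is non negative, convex and positively homogeneous.

For a morphism $f:P^1\to P^0$ between projective modules over an
algebra and a module $Q$ over that algebra, we write $(f,Q)$ for the
induced map $\Hom(P^0,Q)\to\Hom(P^1,Q)$. We use the following theorem
of Fei \cite[Theorem~1.3 and the remark after it]{Fei23}. Let $Q$ be a
finite-dimensional module over a finite-dimensional basic
$k$-algebra, and $\theta$ an element of the Grothendieck group of
projectives. For each sufficiently divisible $r\geq 1$, if
$r\theta=[P^0]-[P^1]$ with $P^0$ and $P^1$ having no common summand,
then a general $f:P^1\to P^0$ satisfies
\[
\dim\ker(f,Q)=\max_{L\subset Q}\langle r\theta,L\rangle,\qquad
\dim\cok(f,Q)=\max_{Q\twoheadrightarrow L}\langle -r\theta,L\rangle .
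\]

\begin{proposition}
\begin{itemize}
\item[a)] We have $e(Y,X)\geq e_Y(\ind X)$ for each ample module $X$.
\item[b)] On each compact subset of $\Theta$, the function $e_Y$ is
  the maximum of finitely many integral linear forms.
\item[c)] Given a rational $\theta\in\Theta$ and finitely many modules
  $Y$, there is a module $X$ whose index is a positive multiple of
  $\theta$ and such that $e(Y,X)=e_Y(\ind X)$ for each of them.
\end{itemize}
\end{proposition}

\begin{proof}
a) Let $f:FM^1\to FM^0$ be given by a presentation of $X$. The long
exact sequence shows that
\begin{equation}\label{eq:ker-cok}
e(X,Y)=\dim\ker(f,GY)+\dim\cok(f,FY).
\end{equation}
If $L$ is a submodule of $GY$, then $\ker(f,L)$ is a subspace of
$\ker(f,GY)$ of dimension at least $\langle\ind X,L\rangle$. If $L$ is
a quotient of $FY$ of finite length, then $\cok(f,L)$ is a quotient of
$\cok(f,FY)$ of dimension at least $\langle-\ind X,L\rangle$.

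b) By a) and Lemma~\ref{ss:bertini}, the function $e_Y$ is finite at
the rational points of $\Theta$. Let $P\subset\Theta$ be compact. For
small $\eps>0$, the set $P-\eps[M]$ lies in the convex hull of
finitely many such points. So there is a constant $c$ such that
\[
\langle-\theta,L\rangle+\eps\dim L\leq c
\]
for all $\theta\in P$ and all quotients $L$ of $FY$ of finite length.
Only those $L$ with $\langle-\theta,L\rangle\geq 0$ matter for the
supremum. They have dimension at most $c/\eps$, and so they give
finitely many linear forms.

c) We add $M$ to the given modules $Y$. By the proof of b), there is
an integer $\nu$ such that, for each $Y$, we have $\m^\nu GY=0$ and
the supremum in $e_Y(\theta)$ is attained at a quotient of
$FY/\m^\nu FY$. We apply Fei's theorem to the algebra
$\Lambda/\m^{\nu+1}\Lambda$ and simultaneously to all the modules
$GY$, $FY/\m^\nu FY$ and $FY/\m^{\nu+1}FY$. We lift the resulting
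general morphism to a morphism $f:FM^1\to FM^0$. Put $Q=\cok(f,FY)$.
Then $Q/\m^\nu Q$ and $Q/\m^{\nu+1}Q$ both have dimension
$\sup\langle-r\theta,L\rangle$. By Nakayama's lemma, we have
$\m^\nu Q=0$, so that $Q$ itself has this dimension. For $Y=M$, we
find that
\[
\Hom_R(M^0,M)\to\Hom_R(M^1,M)
\]
has a cokernel of finite length. Therefore $M^1\to M^0$ is a split
monomorphism on $\Spec^\circ R$ and is part of a presentation of a
module $X$ of index $r\theta$. We conclude by \eqref{eq:ker-cok}.
\end{proof}

\section{The rigid modules in a half-space are connected}

\subsection{Subadditive forms and weights}
\label{ss:weights}
Let $U$ be a direct summand of $M$ and $J$ as in
section~\ref{ss:genus}. We write $U^\perp$ for the category of modules
compatible with $U$. It is closed under extensions by conflations. For
a linear form $w:K\to\Q$, we put $w(X)=w(\ind X)$. We call $w$
{\em subadditive} if
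\[
w([M_i])=0 \mbox{ for } i\notin J \quad\mbox{and}\quad
w([S_j])\geq 0\mbox{ for } j\in J.
\]
If $Y$ belongs to $U^\perp$, the composition factors of $GY$ are among
the $S_j$, $j\in J$. So by Lemma~\ref{ss:index}, we have
$w(W)\leq w(X)+w(Y)$ for each conflation $Y\to W\to X$ in $U^\perp$.

We call $w$ a {\em weight} of $U^\perp$ if both $w$ and $-w$ are
subadditive. Weights are additive on the conflations of $U^\perp$.
They form a space $\cw_U$ isomorphic to the kernel of $B_U$. If $U$ is
not ample, then some local weight vanishes on $U$, and it is a non
zero element of $\cw_U$.

\subsection{Linear programs yield chains of rigid modules}
\label{ss:chain}

\begin{theorem}
Let $w$ be subadditive. Let $X$ and $X'$ be indecomposable rigid
modules in $U^\perp$ with $w(X)<0$ and $w(X')<0$. Then there is a
sequence
\[
X=X_0,\ X_1,\ \ldots,\ X_l=X'
\]
of indecomposable rigid modules in $U^\perp$ such that $w(X_i)<0$ for
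all $i$ and any two consecutive terms are compatible.
\end{theorem}

\begin{proof}
Choose a maximal module $N$ containing $U\oplus X$. For large $a$, the
module $Y=N\oplus X^a$ satisfies $w(Y)<0$. It is ample and belongs to
$U^\perp$. Put $\eta_0=\ind(Y)/\rk(Y)$. Define $N'$ and $\eta_1$
similarly using $X'$, and put $\eta_s=(1-s)\eta_0+s\eta_1$ for
$s\in[0,1]$. Let $D_s$ be the set of $\theta\in\Theta$ such that
\[
\rho(\theta)=\rho(\eta_s)\mbox{ for all local weights }\rho,\qquad
w(\theta)\leq w(\eta_s),\qquad e_U(\theta)=0.
\]
It is convex and contains $\eta_s$. For a parameter $p=(s,t,t')$, let
$v(p)$ be the infimum on $D_s$ of
\[
\phi_p=e_M+t\,e_N+t'e_{N'}.
\]
We only consider parameters on the path formed by the three pieces
\[
(0,t,0),\ t\geq 0;\qquad (s,0,0),\ 0\leq s\leq 1;\qquad
(1,0,t'),\ t'\geq 0.
\]

{\em First step: $v$ is piecewise affine.} Since $e_N(\eta_0)$ and
$e_{N'}(\eta_1)$ vanish, we have $\phi_p(\eta_s)=e_M(\eta_s)$ along
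the path. This is bounded by some integer $\kappa$. As $S_i$ is a
quotient of $FM$, we have $e_M(\theta)\geq-\theta_i$. So in computing
$v(p)$, we may restrict to the set of those $\theta$ such that
$\theta_i\geq-\kappa$ for all $i$ and such that, for some $s$, we have
$\rho(\theta)=\rho(\eta_s)$ for all $\rho$. This set is a rational
polytope contained in $\Theta$. It is compact because
$\sum\theta_i\rk(M_i)=1$ on it. By part b) of
Proposition~\ref{ss:tropical}, it follows that $v(p)$ is the value of
a linear program with rational data, in which $t$ and $t'$ enter the
objective function and $s$ the right hand sides of the constraints.
Hence $v$ is affine between finitely many rational points of the path.
Moreover, for rational $p$, the infimum is attained at a rational
point.

{\em Second step: optimal modules are rigid.} Let $Z$ be a non zero
module in $U^\perp$ such that $\ind(Z)/\rk(Z)$ lies in $D_s$. By part
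a) of Proposition~\ref{ss:tropical}, we have
\begin{equation}\label{eq:optimal}
e(M,Z)+t\,e(N,Z)+t'e(N',Z)\geq v(p)\rk(Z).
\end{equation}
We call $Z$ {\em optimal} for $p$ if equality holds. By part c) of the
proposition, applied to $U$, $M$, $N$ and $N'$, there is an optimal
module for each rational $p$. Suppose that $Z$ is optimal but not
rigid, and let $Z\to W\to Z$ be the conflation given by
Lemma~\ref{ss:improve}. Then $W$ belongs to $U^\perp$, its local
weights are twice those of $Z$, and $w(W)\leq 2w(Z)$. So
$\ind(W)/\rk(W)$ lies in $D_s$. But the left hand side of
\eqref{eq:optimal} for $W$ is strictly smaller than twice that for
$Z$. This contradicts \eqref{eq:optimal} for $W$. So optimal modules
are rigid. The direct sum of two modules optimal for $p$ is optimal
for $p$. Hence any two such modules are compatible.

{\em Third step: we move along the path.} Let $p$ and $q$ be rational
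points on one of the three pieces, between which $v$ is affine.
Suppose first that they lie on the middle piece, and let $Z$ and $Z'$
be optimal for $p$ and $q$. Then $Z\oplus Z'$ is optimal for the
barycentre of $p$ and $q$ with masses $\rk(Z)$ and $\rk(Z')$. So $Z$
and $Z'$ are compatible. Now suppose that $p$ and $q$ lie on one of
the outer pieces, and let $Z$ be optimal for their midpoint. Both
sides of \eqref{eq:optimal} are affine between $p$ and $q$, and they
agree at the midpoint. So $Z$ is optimal for both $p$ and $q$.

Finally, the function $v(0,t,0)$ is bounded and has finitely many
affine pieces. So it is constant for $t\geq t_1$, say. If $Z$ is
optimal for some $t>t_1$, then \eqref{eq:optimal} at $t_1$ shows that
$e(N,Z)=0$. Thus $Z$ is compatible with $X$. Similarly, the modules
optimal for large $t'$ are compatible with $X'$.

Altogether, we have joined $X$ to $X'$ by a finite sequence of rigid
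modules in $U^\perp$ on which $w$ is negative, consecutive terms being
compatible. It remains to choose in each term an indecomposable
summand on which $w$ is negative.
\end{proof}

\section{How to replace one or two summands}

\subsection{Ample rigid modules give Frobenius categories}
\label{ss:frobenius}
Let $U$ be an ample basic rigid module and $X$ a module in $U^\perp$.
By the remark in section~\ref{ss:local}, we have $X_\p\in\add U_\p$
for each non maximal prime $\p$. So a right $\add U$-approximation
$U^0\to X$ is a split epimorphism on $\Spec^\circ R$ and gives a
conflation
\[
\Omega X\to U^0\to X.
\]
The long exact sequence shows that $\Omega X$ belongs to $U^\perp$.
Dually, a left approximation gives a conflation $X\to U^1\to\Sigma X$
in $U^\perp$. Thus $U^\perp$ is a Frobenius category whose
projective-injective objects are those of $\add U$. By
\cite{Happel88}, its stable category is triangulated with suspension
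functor $\Sigma$, whose inverse is $\Omega$. The functor $\Sigma$
preserves the spaces $\EE(X,Y)$. It takes conflations to conflations
up to adding summands from $\add U$ to the middle term. Notice that
$\mu_U(M)$ and $U\oplus\Omega M$ have the same indecomposable summands
if $M$ is a maximal module containing $U$, and that we have
$w(\Omega X)=-w(X)$ for each weight $w$.

\subsection{One missing summand has two completions}
\label{ss:one}
The following lemma is due to Iyama-Wemyss, \cf
\cite[1.25]{IyamaWemyss14}. We give a proof in our setting.

\begin{lemma}
Let $V$ be an ample basic rigid module with $m(V)=1$. Up to
isomorphism, there are exactly two modules $Y$ and $Y^*$ which
complete $V$ to a maximal module. The two completions are mutations of
each other, and there are conflations
\[
Y\to V^1\to Y^* \quad\mbox{and}\quad Y^*\to V^0\to Y
\]
with $V^0$ and $V^1$ in $\add V$.
\end{lemma}

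\begin{proof}
Let $M=V\oplus Y$ be maximal. Since the diagonal of $B$ vanishes, the
coefficient $w$ of $[Y]$ is a weight of $V^\perp$. The indices of the
summands of a maximal module form a basis, so that $w$ takes the value
$1$ or $-1$ on each completion. Two non isomorphic completions are not
compatible. Hence, by Theorem~\ref{ss:chain} applied to $\pm w$, there
is at most one completion of each sign. The mutation $\mu_V$ changes
the sign. So there are exactly two, and in the stable category of
$V^\perp$, we have $\Omega Y\cong Y^*$ and $\Omega Y^*\cong Y$. The
minimal right approximations give the conflations.
\end{proof}

\subsection{Two missing summands give an oriented graph}
\label{ss:graph}
For the rest of this section, let $U$ be a basic rigid module such
that $m(U)=2$ and $B_U$ is invertible. Then $\cw_U$ vanishes, and so
$U$ is ample. Let $\Gamma$ be the graph whose vertices are the
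isomorphism classes of indecomposable rigid modules of $U^\perp$ not
in $\add U$, two distinct vertices being joined if they are
compatible. Its edges correspond to the maximal modules containing
$U$. By Lemma~\ref{ss:one}, each vertex lies on exactly two edges, and
these are related by a simple mutation.

For an edge with vertices $Y$ and $Y'$, we write $\ind_{Y,Y'}$ for the
index with respect to $U\oplus Y\oplus Y'$, taken modulo the classes
of the summands of $U$. Let $S_Y$ and $S_{Y'}$ be the simple modules
associated with $Y$ and $Y'$. We orient the edge from $Y$ to $Y'$ if
the non zero integer $b=\chi(S_{Y'},S_Y)$ is positive. Modulo the
summands of $U$, we then have
\begin{equation}\label{eq:simples}
[S_Y]=-b\,[Y'],\qquad [S_{Y'}]=b\,[Y],\qquad b>0.
\end{equation}
Part b) of the next lemma is one component of the transformation rule
for indices in \cite{DehyKeller08}.

\begin{lemma}
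\begin{itemize}
\item[a)] Each vertex of $\Gamma$ has one incoming and one outgoing
  edge.
\item[b)] Let $Y\to Y'\to Y^*$ be oriented edges and $X\in U^\perp$.
  The coefficient $a(Y',X)$ of $[Y]$ in $\ind_{Y,Y'}(X)$ is the
  opposite of the coefficient of $[Y^*]$ in $\ind_{Y',Y^*}(X)$.
\item[c)] The functor $\Sigma$ induces an automorphism of the oriented
  graph $\Gamma$, and we have $a(\Sigma Y',\Sigma X)=a(Y',X)$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Let $Y$ and $Y^*$ be the neighbours of a vertex $Y'$. Put
$V=U\oplus Y'$ and $M=V\oplus Y$, and consider the conflations of
Lemma~\ref{ss:one}. The first gives $\ind(Y^*)=[V^1]-[Y]$. For the
second, the connecting map $FY\to GY^*$ is surjective. The module
$GY^*$ has some length $\ell>0$ and its composition factors are
isomorphic to $S_Y$. So Lemma~\ref{ss:index} gives
\begin{equation}\label{eq:exchange}
\ell\,[S_Y]=[V^1]-[V^0].
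\end{equation}
Thus the edge between $Y$ and $Y'$ points towards $Y'$ iff $Y'$ occurs
more often in $V^0$ than in $V^1$. Interchanging $Y$ and $Y^*$
interchanges $V^0$ and $V^1$. So exactly one of the two edges points
towards $Y'$.

b) Take a presentation $N^1\to N^0\to X$ with respect to
$N=V\oplus Y^*$. By Lemma~\ref{ss:index}, for the index with respect
to $M$, we have
\[
\ind(X)=\ind(N^0)-\ind(N^1)+[C],
\]
where $C$ is a submodule of $GN^1$. So $[C]$ is a multiple of $[S_Y]$
and its coefficient at $[Y]$ vanishes. The coefficient of $[Y]$ is
$-1$ in $\ind(Y^*)$ and $0$ in the indices of the summands of $V$.
This proves b).

c) The equality \eqref{eq:exchange} holds for any two conflations of
the form given in Lemma~\ref{ss:one}. So both the orientation and the
indices modulo $U$ are read off from conflations in $U^\perp$, and
$\Sigma$ preserves these up to summands in $\add U$.
\end{proof}

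\subsection{The graph is connected}
\label{ss:two}

\begin{theorem}
If $m(U)=2$ and $B_U$ is invertible, then any two maximal modules
containing $U$ are linked by simple mutations which keep $U$.
\end{theorem}

\begin{proof}
We have to show that $\Gamma$ is connected. Let $\Delta$ be a
component. By Lemma~\ref{ss:graph}, it is of the form
\[
\cdots\to Y_{-1}\to Y_0\to Y_1\to Y_2\to\cdots,
\]
where the sequence may be periodic. Put $a_i(X)=a(Y_i,X)$, so that
\[
\ind_{Y_i,Y_{i+1}}(X)=a_{i+1}(X)\,[Y_i]-a_i(X)\,[Y_{i+1}].
\]
By \eqref{eq:simples}, the forms $a_i$ and $a_{i+1}$ are subadditive
with respect to the maximal module $U\oplus Y_i\oplus Y_{i+1}$. Since
$a_i(Y_{i+1})=-1$, Theorem~\ref{ss:chain} shows that each vertex $X$
with $a_i(X)<0$ lies in $\Delta$. Hence
\begin{equation}\label{eq:nonneg}
a_i(X)\geq 0\quad\mbox{for all $i\in\Z$ and all vertices $X\notin\Delta$.}
\end{equation}
The subadditive form $a_0+a_1$ takes the value $-1$ on $Y_1$ and on
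$\Sigma Y_0$, and the value $1$ on $Y_0$. By the same theorem, there
is a path from $Y_1$ to $\Sigma Y_0$ which avoids $Y_0$. So we have
$\Sigma Y_0=Y_h$ for some $h\geq 1$. In particular, $\Delta$ and its
complement are stable under $\Sigma$ and $\Sigma^{-1}$.

Let $X$ be a vertex outside $\Delta$ and put
$M=U\oplus Y_i\oplus Y_{i+1}$. For the conflation
$X\to U^1\to\Sigma X$, the connecting map onto $GX$ is surjective. So
by Lemma~\ref{ss:index}, we have $\ind(X)+\ind(\Sigma X)=[GX]$ modulo
the summands of $U$. By \eqref{eq:simples}, this means that
\[
b\,e(Y_j,X)=a_j(X)+a_j(\Sigma X)\quad\mbox{for } j=i,\,i+1.
\]
It follows that
\[
b\,\langle\ind X,GX\rangle=a_{i+1}(X)\,a_i(\Sigma X)-a_i(X)\,a_{i+1}(\Sigma X).
\]
On the other hand, if $M^1\to M^0\to X$ is a presentation, then
$\langle\ind X,GX\rangle$ equals $e(X,M^0)-e(X,M^1)$. The map
$\EE(X,M^1)\to\EE(X,M^0)$ is surjective because $X$ is rigid. Its
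kernel contains the class of the presentation, which is non zero
because $X$ is not in $\add M$. Therefore
\[
a_{i+1}(X)\,a_i(\Sigma X)<a_i(X)\,a_{i+1}(\Sigma X).
\]
Together with \eqref{eq:nonneg}, this shows that $a_i(X)>0$ for all
$i$ and all $X\notin\Delta$, and that the ratio
$a_i(\Sigma X)/a_i(X)$ is strictly increasing in $i$. We compare its
values at $0$ and at $h$. By part c) of Lemma~\ref{ss:graph}, we have
$a_h(\Sigma X)=a_0(X)$ and $a_h(X)=a_0(\Sigma^{-1}X)$. So we obtain
\[
a_0(\Sigma X)\,a_0(\Sigma^{-1}X)<a_0(X)^2.
\]
This is absurd if we choose $X\notin\Delta$ such that the positive
integer $a_0(X)$ is minimal. Hence $\Gamma=\Delta$.
\end{proof}

\section{NCCRs of genus at most one are linked by mutations}

\subsection{The main theorem}
\label{ss:main}
The statements of the introduction follow from the next theorem, since
$g_U\leq g$.

\begin{theorem}
Let $M$ and $N$ be maximal modules with a common direct summand $U$,
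possibly zero. Then there is a finite sequence of maximal modules
containing $U$ which leads from $M$ to $N$ and in which each step is
of one of the following kinds:
\begin{itemize}
\item[a)] a mutation $\mu_V$, where $m(V)$ is odd and at most
  $2g_U+1$;
\item[b)] the passage between two maximal modules with a common
  summand $V$ such that $B_V$ is invertible and $4\leq m(V)\leq 2g_U$.
\end{itemize}
In particular, if $g_U=0$, then $M$ and $N$ are linked by simple
mutations. If $g_U=1$, they are linked by mutations each of which
replaces one or three summands.
\end{theorem}

\begin{proof}
We use induction on $m(U)$. Suppose first that $B_U$ is invertible, so
that $m(U)=2g_U$. If this number is $0$, we have $M\cong N$. If it is
$2$, we apply Theorem~\ref{ss:two}. Otherwise, the passage from $M$ to
$N$ is a step of kind b).

Now suppose that $\cw_U\neq 0$. Each indecomposable summand $X$ of $M$
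or $N$ defines a linear form $w\mapsto w(X)$ on $\cw_U$. Those coming
from $M$ span the dual of $\cw_U$, and so do those coming from $N$,
because in both cases the indices form a basis of $K$. We claim that,
possibly after applying one step of kind a) to $M$, there is a weight
$w$ which is negative on some indecomposable summand $X$ of $M$ and on
some indecomposable summand $X'$ of $N$.

If $\dim\cw_U\geq 2$, we choose $X$ and $X'$ whose linear forms are
linearly independent, and the claim is clear. Suppose that
$\dim\cw_U=1$. If $U$ is not ample, some local weight $\rho$ belongs
to $\cw_U$, and we take $w=-\rho$. If $U$ is ample, we choose $w$
negative on some summand of $N$. If it is not negative on any summand
of $M$, it is positive on one of them. By section~\ref{ss:frobenius},
it is then negative on a summand of $\mu_U(M)$. Since
$m(U)=2g_U+1$, the mutation $\mu_U$ is a step of kind a). This proves
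the claim.

Let $X=X_0,\ldots,X_l=X'$ be the sequence given by
Theorem~\ref{ss:chain}. No $X_i$ belongs to $\add U$, since
$w(X_i)\neq 0$. For $1\leq i\leq l$, choose a maximal module $N_i$
having $U$, $X_{i-1}$ and $X_i$ as summands. Put $N_0=M$ and
$N_{l+1}=N$. Then $N_i$ and $N_{i+1}$ have the common summand
$V=U\oplus X_i$, and we have $m(V)<m(U)$ and $g_V\leq g_U$. By the
induction hypothesis, they are linked by steps of the required kinds.
\end{proof}

\subsection{Crepant divisors bound the genus}
\label{ss:examples}

\begin{proposition}
Let $\mathcal{Y}\to\Spec R$ be a projective resolution such that the
bounded derived category of $\mathcal{Y}$ is $R$-linearly equivalent
to that of an NCCR of $R$. If the closed fibre has $s$ irreducible
components of dimension two, then $g\leq s$.
\end{proposition}

\begin{proof}
The equivalence identifies the complexes with homology of finite
length with those supported on the closed fibre. In the Grothendieck
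group of the latter, the sheaves of dimension at most one generate a
subgroup of corank at most $s$. The Euler form vanishes on this
subgroup. Indeed, the filtration of $K$-theory with supports by
codimension is rationally multiplicative \cite{GilletSoule87}, and
$\mathcal{Y}$ has dimension three. An antisymmetric form with an
isotropic subgroup of corank at most $s$ has rank at most $2s$.
\end{proof}

By Van den Bergh's theorems, there is a crepant resolution as in the
proposition if $R$ is the completed local ring at a closed point of an
affine threefold which has an NCCR \cite[section~6]{VdB04b}, and also
if $R$ has a projective crepant resolution with fibres of dimension at
most one \cite{VdB04a}. So Theorem~\ref{ss:main} shows that all NCCRs
are linked by mutations in the following cases.
\begin{itemize}
\item[1)] The ring $R$ is a compound Du Val singularity, not
  necessarily isolated, with a projective crepant resolution. Here
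  $s=0$, and simple mutations suffice.
\item[2)] The ring $R$ is a Gorenstein toric singularity whose polygon
  has at most one interior lattice point. An NCCR exists by
  \cite{Broomhead12}, and $s$ is the number of interior lattice
  points. The theorem applies to all NCCRs, whatever the ranks of
  their summands.
\item[3)] The ring $R$ is the completion of the anticanonical ring of
  a del Pezzo surface with Du Val singularities, and the anticanonical
  ring has an NCCR. Here $s=1$.
\item[4)] We have $R=k[[x,y,z]]^H$ for a finite subgroup $H$ of
  $SL_3(k)$ with at most two conjugacy classes of elements without
  eigenvalue $1$. Indeed, the skew group algebra is an NCCR, and by
  the Koszul resolution, the eigenvalues of its matrix $B$ are the
  numbers $\det(1-\gamma)$, where $\gamma$ runs through the conjugacy
  classes. So $2g$ is the number of classes without eigenvalue $1$.
  For example, the finite subgroups of $SO_3(k)$ give $g=0$, and the
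  Heisenberg group of order $27$ gives $g=1$.
\end{itemize}

\end{document}
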